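\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{plaintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\saw}[1]{\left(\!\left(#1\right)\!\right)}

\begin{document}

\title[The $\rho$--invariant and the Casson--Gordon conjecture]
{The $\rho$--invariant, theta series, and the Casson--Gordon conjecture
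for two--bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Casson and Gordon showed in 1975 that if the two--bridge knot $K(m^2,q)$ is
ribbon, then certain $\rho$--invariants of the lens space $L(m^2,q)$ are all
equal to $\pm1$. These invariants count lattice points in triangles. The
conjectured converse was left open by Lisca's gauge theoretic classification of
two--bridge ribbon knots. In this article we prove the converse. The main
ingredients are a gluing formula for the $\rho$--invariant of a lens space whose
integer contribution has a sign, and an extension of Elkies' characterization of
$\Z^n$ to vectors which need not be characteristic.

As an application we show that a homotopy--ribbon two--bridge knot is ribbon, and
that a topologically slice two--bridge knot of prime power determinant is ribbon.
Moreover, a lens space bounds a smooth rational homology ball if and only if it
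bounds a topological one with finite fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The Atiyah--Patodi--Singer $\rho$--invariant of a $3$--manifold is often easy to
compute modulo integers. Its applications to $4$--dimensional topology, however,
depend on its actual size. A classical instance is the work of Casson and Gordon
\cite{CG} on two--bridge knots.

Let $p>q>0$ be coprime. For odd $p$ let $K(p,q)$ be the two--bridge knot whose
double branched cover is the lens space $L(p,q)$. For $0<b<p$ let $\Delta_b$ be
the triangle with vertices $(0,0)$, $(b,0)$, $(b,qb/p)$, and put
\begin{equation}\label{triangle}
 \sigma(b)=\sigma_{p,q}(b):=4\bigl(\operatorname{area}\Delta_b
 -\operatorname{int}\Delta_b\bigr).
\end{equation}
Here $\operatorname{int}$ counts lattice points, with weight $1$ in the interior,
$\frac12$ on the open edges, $\frac14$ at $(b,0)$, and $0$ at the origin. The
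numbers $\sigma(b)$ are the $\rho$--invariants of $L(p,q)$. Casson and Gordon
proved that if $K(p,q)$ is ribbon, then $p=m^2$ and
\begin{equation}\label{CG}
 \sigma(mr)=\pm1\qquad\text{for } r=1,\dots,m-1 .
\end{equation}
The only solutions which their computations produced came from ribbon knots.
The assertion that there are no other solutions is the
\emph{Casson--Gordon conjecture}; see \cite{EL,Mi}.

The known solutions can be listed. Let $\cR$ be the smallest set of coprime pairs
$p>q>0$ which is closed under replacing $q$ by $p-q$ or by its inverse modulo
$p$, and which contains the pairs $(m^2,q)$ with
\begin{itemize}
\item $q=mk\pm1$, where $0<k<m$ and $\gcd(m,k)\le 2$,
\item $q=d(m\pm1)$, where $d>1$ divides $2m\mp1$, or
\item $q=d(m\pm1)$, where $d>1$ is odd and divides $m\pm1$.
\end{itemize}
Lisca \cite{Li} proved that $K(p,q)$ is smoothly slice if and only if it is ribbon,
and that this happens if and only if $(p,q)\in\cR$. His obstruction is Donaldson's
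theorem. Hence his proof neither determines the solutions of \eqref{CG} nor
applies to locally flat discs. Eisermann and Lamm \cite{EL} emphasized that the
lattice point problem remains open, and tested it extensively by computer.
Miller \cite{Mi} examined it in connection with topological sliceness. The two
categories do differ for two--bridge knots: Feller and McCoy \cite{FM} found
examples whose smooth and topological slice genera are not equal.

Our main result settles the conjecture, for even as well as odd $m$.
(See Theorems \ref{onesided} and \ref{main}.)

\begin{plaintheorem}
Let $m\ge2$, and let $0<q<m^2$ be prime to $m$. Then
$\sigma_{m^2,q}(mr)=\pm1$ for $r=1,\dots,m-1$ if and only if $(m^2,q)\in\cR$.
\end{plaintheorem}

In fact, for a suitable orientation of the lens space the inequalities
$\sigma(mr)\ge-1$ already suffice.

Condition \eqref{CG} is an obstruction in the topological category, and so the
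theorem has consequences there. Recall that a knot is \emph{topologically slice}
if it bounds a locally flat disc in $B^4$. It is \emph{homotopy--ribbon} if the
disc can be chosen so that the knot group maps onto the fundamental group of the
disc complement. We obtain the following (Theorems \ref{main} and \ref{knots}).

\begin{plaintheorem}\hfill
\begin{enumerate}
\item A two--bridge knot is homotopy--ribbon if and only if it is ribbon.
\item A two--bridge knot whose determinant is a prime power is topologically slice
if and only if it is ribbon.
\item A lens space bounds a topological rational homology ball with finite
fundamental group if and only if it bounds a smooth rational homology ball.
\end{enumerate}
\end{plaintheorem}

Our proof uses a gluing formula resembling one of Kirk and Lesch \cite{KL}. They determine the
integer in the mod $\Z$ gluing formula for the $\eta$--invariant by finding
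distinguished gluing data, the Calder\'on projector, for which it vanishes. For
any other choice the integer is then a count of crossings, a Maslov index. We
work with the linear plumbing bounded by $L(p,q)$, splitting off one
disc bundle at a time. The gluing data are now integers, the distinguished ones
fill an interval, and the crossings are those of a moving line with lattice
points. Since everything is explicit, the analytic theorems of \cite{KL} are not
needed.

The result is a formula (Theorem \ref{rhogluing})
\[
 \sigma(b)=1+2\,v\cdot(v+w)-2(\nu_++\nu_-).
\]
In this expression $w$ is the sum of the vertices of the plumbing lattice, $v$ is
any vector of the dual lattice which represents the character, and $\nu_\pm$ are
the crossing numbers. The essential point is that $\nu_\pm\ge0$. Thus \eqref{CG}
implies that, in a certain unimodular lattice $U$ of rank $n$, no vector of
$w+2U$ has square length less than $n-3$. The theta series method of Elkies
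\cite{El} then shows that $U\cong\Z^n$. This takes the place of Donaldson's theorem
for one orientation of the lens space. The other orientation is reached by an exact
formula for the sum of the $\sigma(mr)$, and Lisca's analysis of lattice
embeddings finishes the proof.

The contents of the remaining sections are as follows.

In Section \ref{sec2} we fix notation and state Lisca's theorem in the form we
need.

Section \ref{sec3} contains the gluing formula, and Section \ref{sec4} the
characterization of $\Z^n$ (Theorem \ref{theta}).

In Section \ref{sec5} we prove the sum formula (Theorem \ref{sumformula}).

Finally, in Section \ref{sec6} we prove the conjecture, derive the applications,
and indicate what remains open about topologically slice two--bridge knots.

\section{Lens spaces, linear lattices, and Dedekind sums}\label{sec2}

We begin with the arithmetic. Put $\saw{x}=x-\lfloor x\rfloor-\frac12$ for
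$x\notin\Z$ and $\saw{x}=0$ for $x\in\Z$. Counting the lattice points of
$\Delta_b$ column by column gives
\begin{equation}\label{sawform}
\begin{split}
 \sigma(b)&=\frac{2qb^2}{p}-2b+1-2\Bigl\lfloor\frac{qb}{p}\Bigr\rfloor
            -4\sum_{k=1}^{b-1}\Bigl\lfloor\frac{qk}{p}\Bigr\rfloor\\
 &=4\sum_{k=1}^{b-1}\saw{\frac{qk}{p}}+2\saw{\frac{qb}{p}}.
\end{split}
\end{equation}
In particular $\sigma_{p,p-q}=-\sigma_{p,q}$. For a suitable generator $\chi$ of
the character group of $\pi_1L(p,q)$, the number $\sigma(b)$ is the
$\rho$--invariant of $(L(p,q),\chi^b)$, up to an overall sign which depends on
conventions (\cite[Prop.~2.12]{APS}, \cite{CG}).

Expand $p/q$ as a continued fraction $a_1-1/(a_2-\dots-1/a_n)$ with all $a_k\ge2$.
Thus there are integers
\[
 q_0=p>q_1=q>\dots>q_n=1>q_{n+1}=0,\qquad q_{k-1}+q_{k+1}=a_kq_k .
\]
Put $I=I(p,q):=\sum_k(a_k-3)$, and let $0<q^*<p$ be the inverse of $q$ modulo $p$.
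The Dedekind sum
\[
 s(q,p):=\sum_{k\bmod p}\saw{\frac kp}\saw{\frac{qk}p}
\]
is given by the following classical consequence of the reciprocity law
(see \cite{HZ}):
\begin{equation}\label{dedekind}
 12\,s(q,p)=I(p,q)+\frac{q+q^*}{p}.
\end{equation}
Since $s(p-q,p)=-s(q,p)$, it follows that
\begin{equation}\label{Idual}
 I(p,q)+I(p,p-q)=-2 .
\end{equation}

\begin{definition}
The \emph{linear lattice} $\Lambda=\Lambda(p,q)$ has a basis $e_1,\dots,e_n$ with
$e_k\cdot e_k=a_k$, $e_k\cdot e_{k+1}=-1$, and $e_k\cdot e_l=0$ for $|k-l|>1$.
\end{definition}

This lattice is positive definite of determinant $p$. Up to sign it is the
intersection form of the linear plumbing bounded by $L(p,q)$. Let
$e_1^*,\dots,e_n^*$ be the dual basis of the dual lattice $\Lambda^*$. The
recursion for the $q_k$ shows that $pe_1^*=\sum_kq_ke_k$. Reversing the continued
fraction replaces $q$ by $q^*$. Hence
\begin{equation}\label{ends}
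 |e_1^*|^2=\frac qp,\qquad e_1^*\cdot e_n^*=\frac1p,\qquad |e_n^*|^2=\frac{q^*}p .
\end{equation}
Define
\[
 \ell:\Lambda^*\to\Z,\qquad \ell(v):=p\,e_1^*\cdot v=\sum_kq_k\,(v\cdot e_k).
\]
Then $\ell(e_1^*)=q$, $\ell(e_n^*)=1$ and $\ell(\Lambda)=p\Z$. Thus $\ell$ induces
an isomorphism $\Lambda^*/\Lambda\cong\Z/p$.

\begin{theorem}[Lisca \cite{Li}]\label{lisca}
For coprime $p>q>0$ the following are equivalent.
\begin{enumerate}
\item Each of $\Lambda(p,q)$ and $\Lambda(p,p-q)$ embeds in the standard Euclidean
lattice of the same rank.
\item $(p,q)\in\cR$.
\item $L(p,q)$ bounds a smooth rational homology ball.
\end{enumerate}
If they hold, the ball can be taken to be the double cover of $B^4$ branched
along a ribbon surface, and for odd $p$ the knot $K(p,q)$ is ribbon.
\end{theorem}

This is \cite[Thm.~1.2]{Li} together with its proof. There Donaldson's theorem
serves to deduce (1) from (3), and the passage from (1) to (2) is combinatorial.
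The case $\gcd(m,k)=2$ in the definition of $\cR$ arises only for even $m$. It
occurs in Lisca's proof but not in his statement; cf.~\cite{BBL}.

We will need to solve one difference equation. For $h\ge1$ define an
$h$--periodic function on $\Z$ by
\[
 \beta_h(j):=\saw{\frac{2j+1}{2h}}.
\]
Its sum over a period is zero, and
\begin{equation}\label{beta}
 \beta_h(0)=-\frac12+\frac1{2h},\qquad
 \beta_h(j)=\saw{\frac jh}+\frac1{2h}\quad\text{if } h\nmid j .
\end{equation}

\begin{lemma}\label{solve}
Let $q$ be prime to $h$. Suppose that $A:\Z/h\to\Q$ has mean value $\bar A$ and
satisfies $A(j+q)-A(j)=2\beta_h(j)$ for all $j$. Then
\begin{equation}\label{atzero}
 A(0)=\bar A+2s(q,h)+\frac{h-1}{2h}.
\end{equation}
If $t$ is odd and $t\equiv q \pmod h$, then
\begin{equation}\label{athalf}
 A\Bigl(\frac{t-1}2\Bigr)=\bar A-s(q,h)
 +\frac14\sum_{r=1}^{h-1}(-1)^{\lfloor tr/h\rfloor}.
\end{equation}
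\end{lemma}

\begin{proof}
Summation by parts gives
\[
 hA(j)-h\bar A=\sum_{k=0}^{h-1}(k+1)\bigl(A(j+qk+q)-A(j+qk)\bigr).
\]
For $0\le k<h$ the difference $(k+1)/h-\beta_h(k)$ is constant. Since $\beta_h$
has sum zero we obtain
\begin{equation}\label{green}
 A(j)=\bar A+2\sum_{k\bmod h}\beta_h(k)\,\beta_h(j+qk).
\end{equation}
For $j=0$ the sum equals $s(q,h)+(h-1)/4h$ by \eqref{beta}. This proves
\eqref{atzero}.

For $j=(t-1)/2$ the sum in \eqref{green} consists of the terms of odd index in
$s(t,2h)$. Hence it equals $s(t,2h)-s(q,h)$, and it remains to check the identity
\begin{equation}\label{hardy}
 \sum_{r=1}^{h-1}(-1)^{\lfloor tr/h\rfloor}=8s(t,2h)-4s(q,h)
\end{equation}
(cf.~\cite{Si}). The odd function $\psi(x)=2\saw{x}-4\saw{x/2}$ vanishes on $\Z$
and equals $(-1)^{\lfloor x\rfloor}$ elsewhere. So twice the left hand side of
\eqref{hardy} is $\sum_{r\bmod 2h}\psi(r/h)\psi(tr/h)$. Expand the product. In the
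two mixed terms combine $r$ with $r+h$, using $\saw{x}+\saw{x+\frac12}=\saw{2x}$ and
the fact that $t$ is odd. The result is $(8-8-8)s(q,h)+16s(t,2h)$, as required.
\end{proof}

\section{The gluing formula and its integer contribution}\label{sec3}

Let $\Char(\Lambda)$ be the set of $c\in\Lambda^*$ such that
$c\cdot x\equiv|x|^2\pmod 2$ for all $x\in\Lambda$. Thus
$\Char(\Lambda)=\kappa+2\Lambda^*$, where $\kappa$ is defined by
$\kappa\cdot e_k=a_k-2$. We have
\[
 \ell(\kappa)=\sum_k(q_{k-1}-2q_k+q_{k+1})=p-q-1 .
\]
Hence we can attach an integer $j(c)$ to each $c\in\Char(\Lambda)$ by
\[
 \ell(c)=2j(c)+1-p-q .
\]
Notice that
\begin{equation}\label{labels}
 j(\kappa)=p-1,\qquad j(c+2v)=j(c)+\ell(v),\qquad j(-c)=p+q-1-j(c).
\end{equation}

\begin{definition}
For $j\in\Z/p$ let
\[
 D(j):=\min\Bigl\{\frac{|c|^2-n}{4}\ \Big|\ c\in\Char(\Lambda),\
 j(c)\equiv j \!\!\pmod p\Bigr\}.
\]
\end{definition}

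By \eqref{labels} we have $D(q-1-j)=D(j)$.

Splitting off the first vertex leaves the lattice $\Lambda'=\Lambda(q,q_2)$ spanned
by $e_2,\dots,e_n$. Primes will indicate objects belonging to $\Lambda'$. For
$c\in\Char(\Lambda)$ let $c'\in\Char(\Lambda')$ be the orthogonal projection of $c$.
We allow the zero lattice $\Lambda(1,0)$, for which $j(0)=0$ and $D=0$.

The integer attached to this splitting is, for $j\in\Z$,
\[
\begin{split}
 \mu(j):={}&\#\{(x,y)\in\Z^2\mid x,y\ge1,\ px+qy\le j\}\\
        &+\#\{(x,y)\in\Z^2\mid x,y\le0,\ px+qy> j\}.
\end{split}
\]
It is non--negative, and it vanishes precisely for $0\le j<p+q$. Replacing $x$ by
$x+1$ shows that
\begin{equation}\label{mujump}
 \mu(j+p)-\mu(j)=\#\{y\ge1\mid qy\le j\}-\#\{y\le0\mid qy>j\}
 =\Bigl\lfloor\frac jq\Bigr\rfloor .
\end{equation}
We add up the contributions of the successive splittings by setting
\[
 \nu(c):=\mu(j(c))+\nu'(c'),
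\]
with $\nu=0$ for the zero lattice. Thus $\nu(c)$ is a non--negative integer.

\begin{prop}\label{gluing}
For all $c\in\Char(\Lambda)$ and all $j\in\Z$,
\begin{gather}
 \frac{|c|^2-n}{4}=D(j(c))+2\nu(c),\label{glue}\\
 D(j+q)-D(j)=2\beta_p(j).\label{diff}
\end{gather}
\end{prop}

\begin{proof}
Both formulas are trivial for the zero lattice. Assume that they hold for
$\Lambda'$.

Let $c\in\Char(\Lambda)$ and put $c_1=c\cdot e_1$, so that $c_1\equiv a_1\pmod2$.
From $\ell(c)=qc_1+\ell'(c')$ and $p=a_1q-q_2$ we find
\[
 j'(c')=j(c)+q_2-q\,\frac{a_1+c_1}{2}.
\]
Hence $c\mapsto(j(c),c')$ is a bijection from $\Char(\Lambda)$ onto the set of pairs
$(j,c')\in\Z\times\Char(\Lambda')$ with $j'(c')\equiv j+q_2\pmod q$.

The orthogonal complement of $\Lambda'$ is spanned by $pe_1^*$, which has square
length $pq$. Therefore $|c|^2=\ell(c)^2/pq+|c'|^2$, and \eqref{glue} for $\Lambda'$
gives
\begin{equation}\label{step}
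 \frac{|c|^2-n}{4}=F(j(c))+2\nu'(c'),
\end{equation}
where
\[
 F(j):=\frac{(2j+1-p-q)^2}{4pq}-\frac14+D'(j+q_2),\qquad j\in\Z .
\]
For any prescribed value of $j(c)$ we can choose $c'$ to be shortest in its class,
that is, with $\nu'(c')=0$. Consequently $D(j)$ is the minimum of $F$ on $j+p\Z$.

Since $q$ divides $p+q_2$, equation \eqref{diff} for $\Lambda'$ yields
\[
\begin{split}
 F(j+p)-F(j)&=\frac{2j+1-q}{q}+D'(j)-D'(j+q_2)\\
 &=\frac{2j+1-q}{q}-2\beta_q(j)=2\Bigl\lfloor\frac jq\Bigr\rfloor .
\end{split}
\]
Comparing with \eqref{mujump} we see that $F-2\mu$ is $p$--periodic. The function
$\mu$ is non--negative and has a zero in each residue class modulo $p$. It follows
that $F=D+2\mu$. Together with \eqref{step} this proves \eqref{glue}.

Finally, if $0\le j<p$ then $\mu(j)=\mu(j+q)=0$, and so
\[
 D(j+q)-D(j)=F(j+q)-F(j)=\frac{2j+1-p}{p}=2\beta_p(j). \qedhere
\]
\end{proof}

\begin{remark}
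By the work of Ozsv\'ath and Szab\'o \cite{OS1,OS2}, the numbers $D(j)$ are the
Heegaard Floer correction terms of $L(p,q)$, suitably oriented. The equality $D=F$
on $0\le j<p+q$ is a form of their recursion. Equation \eqref{diff} and the
relation of the correction terms to Dedekind sums are also known; see
\cite{LL,JRW}. We have given a direct proof in order to keep track of $\nu$ and of
the labels. No Floer theory is used in this article.
\end{remark}

We now pass to the $\rho$--invariant. Put
\[
 w:=e_1+\dots+e_n\in\Lambda,\qquad f:=e_1^*-e_n^* .
\]
Taking products with the $e_k$ shows that $w=\kappa+e_1^*+e_n^*$. Moreover
\begin{equation}\label{wnorm}
 |w|^2=n+I+2,\qquad w\cdot f=0,\qquad |f|^2=\frac{q+q^*-2}{p}.
\end{equation}
The vector $w$ need not be characteristic, but it is the midpoint of the
characteristic covectors $w+f=\kappa+2e_1^*$ and $w-f=\kappa+2e_n^*$.

\begin{lemma}\label{Dzero}
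We have $\nu(w\pm f)=0$. Consequently
\[
 D(0)=\frac{|w|^2+|f|^2-n}{4}=3s(q,p)+\frac{p-1}{2p},
\]
and the mean value of $D$ is $s(q,p)$.
\end{lemma}

\begin{proof}
We claim that $\nu$ vanishes at $\kappa$, $\kappa+2e_1^*$ and $\kappa+2e_n^*$. By
\eqref{labels} their labels are $p-1$, $p+q-1$ and $p$, and $\mu$ vanishes at each
of these. This proves the claim for $n=1$. For $n\ge2$ their projections are
$\kappa'$, $\kappa'$ and $\kappa'+2(e_n^*)'$, so the claim follows by induction.

The first expression for $D(0)$ is \eqref{glue} for $c=w-f$. The second follows from
\eqref{wnorm} and \eqref{dedekind}. The mean value is then obtained from
\eqref{diff} and \eqref{atzero}.
\end{proof}

\begin{theorem}\label{rhogluing}
Let $0<b<p$. Then
\begin{equation}\label{sigmaD}
 \sigma(b)=1+D(qb)+D(-qb)-2D(0).
\end{equation}
For every $v\in\Lambda^*$ with $\ell(v)\equiv qb\pmod p$ we have
\begin{equation}\label{rhoglue}
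 \sigma(b)=1+2\,v\cdot(v+w)-2(\nu_++\nu_-),\qquad \nu_\pm:=\nu(w+2v\pm f).
\end{equation}
If instead $v\in\Lambda$, then the right hand side of \eqref{rhoglue} equals $1$.
\end{theorem}

\begin{proof}
By \eqref{diff} and \eqref{beta},
\begin{align*}
 D(qb)-D(0)&=2\sum_{k=0}^{b-1}\beta_p(qk)
   =2\sum_{k=1}^{b-1}\saw{\frac{qk}{p}}+\frac bp-1,\\
 D(-qb)-D(0)&=-2\sum_{k=1}^{b}\beta_p(-qk)
   =2\sum_{k=1}^{b}\saw{\frac{qk}{p}}-\frac bp .
\end{align*}
Adding these and using \eqref{sawform} gives \eqref{sigmaD}.

Now let $v\in\Lambda^*$ be arbitrary and put $a=\ell(v)$. The labels of $w+2v-f$
and $w+2v+f$ are congruent to $a$ and $a+q-1$ modulo $p$, and
$D(a+q-1)=D(-a)$. Add the two instances of \eqref{glue}. By the parallelogram law,
\[
 \frac{|w+2v|^2+|f|^2-n}{2}=D(a)+D(-a)+2(\nu_++\nu_-).
\]
Subtracting $2D(0)=(|w|^2+|f|^2-n)/2$ we obtain
\[
 2\,v\cdot(v+w)=D(a)+D(-a)-2D(0)+2(\nu_++\nu_-).
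\]
In view of \eqref{sigmaD} this proves both remaining assertions.
\end{proof}

Since $\nu_\pm\ge0$, we have the following consequence.

\begin{cor}\label{long}
If $v\in\Lambda$, then $|w+2v|^2\ge n+I+2$. If $v\in\Lambda^*$ and
$\ell(v)\equiv qb\pmod p$ with $0<b<p$, then
\[
 |w+2v|^2\ge n+I+2\sigma(b).
\]
\end{cor}

\section{Theta series and unimodular lattices}\label{sec4}

Elkies \cite{El} proved that a positive definite unimodular lattice of rank $n$ is
isomorphic to $\Z^n$ if all its characteristic vectors have square length at least
$n$. The characteristic vectors form a single class modulo twice the lattice. We
need a statement about an arbitrary class. We follow Elkies' argument, using the
group $\Gamma(2)$ in place of the theta group.

\begin{theorem}\label{theta}
Let $U$ be a positive definite unimodular integral lattice of rank $n$, and let
$w\in U$. If $|c|^2\ge n-3$ for all $c\in w+2U$, then $U\cong\Z^n$.
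\end{theorem}

\begin{proof}
For $\tau$ in the upper half plane and real $x$ write $z^x=e^{\pi i\tau x}$. For
$u\in U$ put
\[
 G_u(\tau):=\sum_{v\in U}(-1)^{u\cdot v}z^{|v|^2},\qquad
 H_u(\tau):=\sum_{c\in u+2U}z^{|c|^2/4}.
\]
Let $\xi$ be a characteristic vector of $U$. Then
\begin{equation}\label{poisson}
 G_u(\tau+1)=G_{u+\xi}(\tau),\qquad G_u(-1/\tau)=(\tau/i)^{n/2}H_u(\tau),
\end{equation}
the second formula being Poisson summation. The Jacobi theta functions
\[
 \theta_2=\sum_{k\in\Z}z^{(k+1/2)^2},\qquad \theta_3=\sum_{k\in\Z}z^{k^2},\qquad
 \theta_4=\sum_{k\in\Z}(-1)^kz^{k^2}
\]
are the series $H_1$, $G_0=H_0$ and $G_1$ of the lattice $\Z$. They have no zeros in
the upper half plane.

Let $a\ge n-3$ be the minimum of $|c|^2$ on $w+2U$, and consider the holomorphic
function
\[
 R:=\frac{G_w}{\theta_4^{\,a}\,\theta_3^{\,n-a}} .
\]
It is a power series in $z$ with constant term $1$. Applying \eqref{poisson} to $U$
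and to $\Z$ we find
\begin{equation}\label{cusps}
 R(-1/\tau)=\frac{H_w}{\theta_2^{\,a}\,\theta_3^{\,n-a}}(\tau),\qquad
 R(1-1/\tau)=\frac{H_{w+\xi}}{\theta_3^{\,a}\,\theta_2^{\,n-a}}(\tau).
\end{equation}
All square lengths in $w+2U$ are congruent to $a$ modulo $4$, and
$\theta_2=2z^{1/4}(1+z^2+\cdots)$. Hence $R(-1/\tau)$ is also a power series in $z$.

It follows that $R$ is invariant under $\tau\mapsto\tau+2$ and under the conjugate of
this map by $\tau\mapsto-1/\tau$. These two maps generate $\Gamma(2)/\{\pm1\}$. The
group $\Gamma(2)$ has the three cusps $\infty$, $0$, $1$, and we have just seen that
$R$ is holomorphic at the first two.

Since $\Gamma(2)$ is normal in $SL_2(\Z)$, the function $R(1-1/\tau)$ is
$2$--periodic. Thus it is a holomorphic function of $z$ on the punctured unit disc.
By \eqref{cusps} and $n-a\le3$ it is $O(|z|^{-3/4})$ as $z\to0$, so the singularity
is removable. Therefore $R$ is holomorphic on the compactified modular curve, and
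$R=1$.

Comparing the coefficients of $z$ in $G_w=\theta_4^{\,a}\theta_3^{\,n-a}$ gives
\[
 \sum_{|v|^2=1}(-1)^{w\cdot v}=-2(2a-n).
\]
So $U$ has at least $2a-n\ge n-6$ pairs of unit vectors. Splitting off all unit
vectors we write $U=\Z^k\oplus U_0$, where $U_0$ is unimodular, has rank at most
$6$, and has no unit vectors. Every positive definite unimodular lattice of rank
less than $8$ is standard \cite[Ch.~16]{CS}, and hence $U_0=0$.
\end{proof}

\begin{remark}
The bound $n-3$ cannot be lowered. A vector of square length $4$ in $E_8$ is
shortest in its class modulo $2E_8$.
\end{remark}

\section{The sum of the Casson--Gordon invariants}\label{sec5}

From now on $p=m^2$. Put
\[
 U:=\{v\in\Lambda^*\mid \ell(v)\equiv0\!\!\pmod m\}=\Lambda+\Z\,me_1^* .
\]
By \eqref{ends} we have $|me_1^*|^2=q$. So $U$ is integral, and it is unimodular
because it contains $\Lambda$ with index $m$. If $L(p,q)$ bounds a rational homology
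ball, then $U$ is, up to sign, the intersection form of the union of the ball and the
plumbing. The comparison of its characteristic vectors with correction terms is
familiar in that setting (cf.~\cite{GJ}). Here no ball is assumed to exist.

The integer $t:=q(m+1)+m^2$ is odd and congruent to $q$ modulo $m$. Set
\[
 J:=\Bigl\{j\in\Z/p\ \Big|\ j\equiv\frac{t-1}{2}\!\!\pmod m\Bigr\},\qquad
 \eps_r:=(-1)^{\lfloor tr/m\rfloor}.
\]

\begin{lemma}\label{parity}\hfill
\begin{enumerate}
\item The characteristic vectors of $U$ are the $c\in\Char(\Lambda)$ whose label
$j(c)$ lies in $J$ modulo $p$.
\item For $0<r<m$ the number $\sigma(mr)$ is an integer congruent to $\eps_r$
modulo $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. A vector $c$ is characteristic for $U$ if and only if $c\in\Char(\Lambda)$ and
$c\cdot me_1^*=\ell(c)/m$ is an integer congruent to $q$ modulo $2$. The latter
condition reads $2j(c)+1-m^2-q\equiv mq\pmod{2m}$, that is,
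$2j(c)\equiv t-1\pmod{2m}$.

2. The first line of \eqref{sawform} shows that $\sigma(mr)$ is an integer and that
\[
 \sigma(mr)\equiv1+2\Bigl((q+m)r+\Bigl\lfloor\frac{qr}{m}\Bigr\rfloor\Bigr)
 =1+2\Bigl\lfloor\frac{tr}{m}\Bigr\rfloor\pmod4 . \qedhere
\]
\end{proof}

By \eqref{sigmaD}, the numbers $\sigma(mr)$ involve the values of $D$ on the
multiples of $m$. In general $J$ is a different coset. Nevertheless the sums over
the two cosets can be compared.

\begin{theorem}\label{sumformula}
For every $0<q<m^2$ prime to $m$,
\[
 \sum_{j\in J}D(j)=\frac14\sum_{r=1}^{m-1}\bigl(\eps_r-\sigma(mr)\bigr).
\]
\end{theorem}

\begin{proof}
Define $A:\Z/m\to\Q$ by $A(j):=\sum_{k=0}^{m-1}D(j+mk)$. For $0\le j<m$ equation
\eqref{diff} gives
\[
 A(j+q)-A(j)=\sum_{k=0}^{m-1}\frac{2j+2mk+1-m^2}{m^2}=\frac{2j+1-m}{m}=2\beta_m(j).
\]
By Lemma \ref{Dzero} the mean value of $A$ is $m\,s(q,p)$. Hence Lemma \ref{solve}
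with $h=m$ yields
\begin{align}
 A(0)&=m\,s(q,p)+2s(q,m)+\frac{m-1}{2m},\label{A0}\\
 \sum_{j\in J}D(j)&=m\,s(q,p)-s(q,m)+\frac14\sum_{r=1}^{m-1}\eps_r .\label{AJ}
\end{align}
On the other hand, summing \eqref{sigmaD} and using \eqref{A0} and Lemma \ref{Dzero}
we find
\[
 \sum_{r=1}^{m-1}\sigma(mr)=m-1+2A(0)-2mD(0)=4s(q,m)-4m\,s(q,p).
\]
Inserting this into \eqref{AJ} completes the proof.
\end{proof}

\begin{example}
Let $(p,q)=(25,1)$. The values of $\sigma(5r)$ are $-7,-11,-11,-7$, and all $\eps_r$
are $1$. The values of $D$ on $J=\{0,5,10,15,20\}$ are $6,2,0,0,2$. Both sides of
the sum formula equal $10$.
\end{example}

\section{The Casson--Gordon conjecture and applications to two--bridge knots}
\label{sec6}

By \eqref{Idual}, the inequality $I\ge-1$ holds for at least one of the pairs
$(p,q)$ and $(p,p-q)$. For that pair half of the Casson--Gordon condition is enough.

\begin{theorem}\label{onesided}
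Let $p=m^2$, let $0<q<p$ be prime to $m$, and assume that $I(p,q)\ge-1$. If
$\sigma(mr)\ge-1$ for $r=1,\dots,m-1$, then $\sigma(mr)=\eps_r$ for all these $r$,
and $(p,q)\in\cR$.
\end{theorem}

\begin{proof}
A vector $v\in U$ either lies in $\Lambda$ or satisfies $\ell(v)\equiv qmr\pmod p$
for some $0<r<m$. In both cases Corollary \ref{long} gives
\[
 |w+2v|^2\ge n+I-2\ge n-3 .
\]
By Theorem \ref{theta} we have $U\cong\Z^n$. In particular $\Lambda(p,q)$ embeds in
$\Z^n$.

Every characteristic vector of $\Z^n$ has square length at least $n$. By Lemma
\ref{parity}(1) this means that $D\ge0$ on $J$. On the other hand, the hypothesis
and Lemma \ref{parity}(2) give $\sigma(mr)\ge\eps_r$. Thus the terms on the left of
the formula of Theorem \ref{sumformula} are non--negative, while those on the right
are non--positive. We conclude that
\begin{equation}\label{vanish}
 D=0\ \text{ on } J,\qquad \sigma(mr)=\eps_r\ \text{ for } 0<r<m .
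\end{equation}

It remains to treat the pair $(p,p-q)$, whose data we mark with ${}^\vee$. Equation
\eqref{diff} for this pair reads $D^\vee(j-q)-D^\vee(j)=2\beta_p(j)$. Hence the
function $j\mapsto D^\vee(j)+D(j+q)$ on $\Z/p$ is invariant under translation by
$q$, and so it is constant. Furthermore
\[
 t^\vee=m^2(m+3)-t\equiv-t\pmod{2m},
\]
so that $(t^\vee-1)/2\equiv(t-1)/2-q\pmod m$. In other words $J^\vee=J-q$. By
\eqref{vanish}, $D^\vee$ is therefore constant on $J^\vee$.

We have $\sigma^\vee(mr)=-\sigma(mr)=\pm1$, and hence $\sigma^\vee(mr)=\eps^\vee_r$ by
Lemma \ref{parity}(2). Theorem \ref{sumformula} now shows that the constant value of
$D^\vee$ on $J^\vee$ is zero. Thus every characteristic vector of $U^\vee$ has square
length at least $n^\vee$. By Elkies' theorem, or by Theorem \ref{theta}, the lattice
$U^\vee$ is standard. So $\Lambda(p,p-q)$ embeds in $\Z^{n^\vee}$, and Theorem
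\ref{lisca} gives $(p,q)\in\cR$.
\end{proof}

We can now state the main result in full.

\begin{theorem}\label{main}
For coprime $p>q>0$ the following are equivalent.
\begin{enumerate}
\item $p$ is a square $m^2$, and $\sigma_{p,q}(mr)=\pm1$ for $r=1,\dots,m-1$.
\item $(p,q)\in\cR$.
\item $L(p,q)$ bounds a smooth rational homology ball.
\item $L(p,q)$ bounds a topological rational homology ball with finite fundamental
group.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (1) and (2) are unchanged when $q$ is replaced by $p-q$. Hence (1)
implies (2) by \eqref{Idual} and Theorem \ref{onesided}.

By Theorem \ref{lisca}, (2) and (3) are equivalent, and they imply that $L=L(p,q)$
bounds a rational homology ball which is a double cover of $B^4$ branched along a
ribbon surface. Such a cover is built from handles of index at most $2$. Its
fundamental group is thus a quotient of $\pi_1L$, and (4) follows.

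That (4) implies (1) is the argument of Casson and Gordon \cite{CG}, which we recall.
Let $W$ be as in (4). By duality $p=m^2$, and the kernel of $H_1(L)\to H_1(W)$ is the
subgroup of order $m$. So for $0<r<m$ the non--trivial character $\chi^{mr}$ extends
to a character $\alpha$ of $\pi_1W$. As $W$ has signature zero,
\[
 \sigma(mr)=\pm\sign_\alpha(W).
\]
This signature formula is valid for topological $W$. Indeed, the twisted and
untwisted signatures of a closed oriented topological $4$--manifold agree for a
character of finite order, because the reduced bordism groups of a finite cyclic
group are torsion.

Now $H_*(L;\C_\alpha)=0$ and $H_0(W;\C_\alpha)=0$. Since $\pi_1W$ is finite,
$H_1(W;\C_\alpha)=0$ as well. By duality the twisted homology of $W$ is concentrated
in degree $2$, and the intersection form on it is non--degenerate. Its rank is the
Euler characteristic of $W$, which is $1$. Hence $\sigma(mr)=\pm1$.
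\end{proof}

\begin{theorem}\label{knots}
Let $K$ be a two--bridge knot. Suppose that either
\begin{enumerate}
\item $K$ is homotopy--ribbon, or
\item $K$ is topologically slice and its determinant is a prime power.
\end{enumerate}
Then $K$ is ribbon.
\end{theorem}

\begin{proof}
Write $K=K(p,q)$, so that $p$ is the determinant. The double cover $W$ of $B^4$
branched along a locally flat slice disc is a rational homology ball with boundary
$L(p,q)$. In particular $p=m^2$.

In the first case we can choose the disc so that $\pi_1L(p,q)\to\pi_1W$ is onto.
Then condition (4) of Theorem \ref{main} holds.

In the second case we use the slice obstruction of Casson and Gordon
\cite[Thms.~2 and 3]{CG}. For a slice knot $K(m^2,q)$ it states that
$|\sigma(mr)|\le1$ whenever $\chi^{mr}$ is non--trivial of prime power order. It
applies to locally flat discs, since these have normal bundles \cite[\S9.3]{FQ};
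cf.~\cite{Mi}. If $m$ is a prime power, this covers all $0<r<m$. The numbers
$\sigma(mr)$ are odd by Lemma \ref{parity}, so condition (1) of Theorem \ref{main}
holds.

In either case $(p,q)\in\cR$, and $K$ is ribbon by Theorem \ref{lisca}.
\end{proof}

\begin{remark}
We do not decide whether every topologically slice two--bridge knot is ribbon. When
$m$ has two distinct prime factors, the slice obstruction used above says nothing
about some of the $\sigma(mr)$, and these cannot be omitted from \eqref{CG}. Miller
\cite{Mi} exhibits two--bridge knots which are not slice although they pass the test
at all characters of prime power order. By Theorem \ref{knots}, a two--bridge knot
which is topologically but not smoothly slice would have to be a topologically slice
knot which is not homotopy--ribbon.
\end{remark}

\end{document}
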